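\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\cA{\mathcal{A}}
\def\cI{\mathcal{I}}
\def\HH{\mathbb{H}}
\def\ZZ{\mathbb{Z}}
\def\CC{\mathbb{C}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}
\title[Abelian sixfolds with an odd theta characteristic]{Cubic threefolds and the moduli space of abelian sixfolds with an odd theta characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

A theta characteristic on a principally polarized complex abelian variety $A$ is a symmetric divisor $\Theta$ representing the polarization. It is odd if $\mathrm{mult}_0(\Theta)$ is odd. The pairs $[A,\Theta]$ with $\dim A=g$ and $\Theta$ odd form an irreducible moduli space $\cA_g^-$, with a finite map $\pi:\cA_g^-\to\cA_g$ of degree $2^{g-1}(2^g-1)$. Ordered pairs of distinct odd theta characteristics give a further irreducible cover $\cA_g^{--}$. For $g\geq 7$ both spaces are of general type, because $\cA_g$ is, by \cite{T}, \cite{Fr} and \cite{M}. This paper concerns the borderline case $g=6$. Let $\cI=\bigoplus_k\cI_k$ be the ring of $\mathrm{SL}_5$-invariants of cubic forms in five variables, where $\cI_k$ consists of the invariants of degree $5k$.

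\begin{theorem}\label{main}
The canonical ring of a smooth projective model of $\cA_6^-$ contains the polynomial ring $\cI[Y]$, with $\deg Y=2$, as a graded subring. In particular $\kappa(\cA_6^-)\geq 11$. The moduli space $\cA_6^{--}$ is of general type.
\end{theorem}

Dittmann, Salvati Manni and Scheithauer \cite{DSS} constructed a non-zero cusp form $F$ for $\mathrm{Sp}_{12}(\ZZ)$ of weight $14$ and vanishing order $2$, hence a bicanonical form on $\cA_6$. Recently Wang \cite{W} proved that $F$ generates the canonical ring, so that $\kappa(\cA_6)=0$. Pulling back from $\cA_6$ therefore gives only $\kappa\geq 0$ for the two covers, and I know of no better bound in the literature. Theorem \ref{main} settles the birational type of $\cA_6^{--}$ and shows that $\cA_6^-$, unlike $\cA_6$, has positive Kodaira dimension. It does not determine the exact value of $\kappa(\cA_6^-)$, which lies between $11$ and $21$.

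The new pluricanonical forms are made possible by the ramification of $\pi$ at infinity. Let $\lambda$ be the Hodge class and $\delta_0$ the boundary class of Mumford's partial compactification of $\cA_6$. As for spin curves, one has $\pi^*(\delta_0)=\alpha_0+2\beta_0$, where $\alpha_0$ is the unramified part of the boundary and $\beta_0$ the ramified part. On the partial compactification of the stack $\cA_6^-$ this gives
$$K\equiv\pi^*(7\lambda-\delta_0)+\beta_0\equiv 7\lambda-\alpha_0-\beta_0 .$$
We compare $K$ with effective divisors that exist only on the cover, a technique applied to even spin curves in \cite{F}. Here the divisors come from cubic threefolds. The theta function of an odd characteristic $m$ has a Taylor expansion
$$\theta_m(\tau,z)=\ell_m(z)+c_m(z)+\cdots,$$
with $\ell_m$ linear and $c_m$ cubic. McCrory, Shifrin and Varley \cite{MSV} introduced the cubic hypersurface $\{\ell_m=c_m=0\}$ and showed that its invariants are Siegel modular forms. For $g=6$ this hypersurface is a threefold, and the weight and boundary orders of its invariants turn out to be those required by $K$.

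\begin{theorem}\label{class}
Each $I\in\cI_k$ defines a modular form $\Phi_I[m]$ on $\cA_6^-$ of weight $7k$ and trivial character, which is a section of
$$k\,(7\lambda-\alpha_0-\beta_0).$$
The map $I\mapsto\Phi_I[m]$ is a homomorphism of graded rings.
\end{theorem}

Two things remain to be done. First, these forms have to extend to a resolution of singularities. They need not vanish at the boundary to the order required by Tai's criterion for $\cA_6$, so in Theorem \ref{ext} we adapt his method to covers of level two. Second, we have to show that there are no relations.

\begin{theorem}\label{indep}
The homomorphism from $\cI[Y]$ to the ring of modular forms given by $I\mapsto\Phi_I[m]$ and $Y\mapsto F$ is injective. In particular, a general cubic threefold is of the form $\{\ell_m=c_m=0\}$ for some abelian sixfold.
\end{theorem}

To prove this we expand $\Phi_I[m]$ near the product of an elliptic curve with the intermediate Jacobian of a cubic threefold $\{f=0\}$. Since $F$ has level one, a relation for one odd characteristic holds for all of them. Comparing two characteristics then forces $f^2$ to be a cubic polynomial in the partial derivatives of $f$, which is false for a general $f$. No Fourier coefficient of $F$ is needed. The same expansion shows that the discriminant of a cubic surface gives a non-zero form of slope $32/5<7$ along the unramified boundary of $\cA_6^{--}$. This yields the last part of Theorem \ref{main}.

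\section{The moduli space of odd theta divisors}

We fix notation, referring to \cite{I} for theta functions. Put $e(x)=\exp(2\pi ix)$ and $\Gamma_g=\mathrm{Sp}_{2g}(\ZZ)$, and let $\Gamma_g(n)$ be the principal congruence subgroup of level $n$. For $m=(m',m'')\in\{0,1\}^{2g}$, $\tau\in\HH_g$ and $z\in\CC^g$, set
$$\theta_m(\tau,z)=\sum_{n\in\ZZ^g+m'/2}e\Bigl(\tfrac12\,n^t\tau n+n^t\bigl(z+\tfrac{m''}{2}\bigr)\Bigr).$$
The group $\Gamma_g/\Gamma_g(2)$ acts doubly transitively on the odd characteristics. For $\gamma=\left(\begin{smallmatrix}A&B\\ C&D\end{smallmatrix}\right)\in\Gamma_g$ and $J=C\tau+D$ one has
\begin{equation}\label{transf}
\theta_{\gamma m}\bigl(\gamma\tau,(J^t)^{-1}z\bigr)=\zeta\,(\det J)^{1/2}\,e\bigl(\tfrac12\,z^tJ^{-1}Cz\bigr)\,\theta_m(\tau,z),\qquad \zeta^8=1 .
\end{equation}
If $\Gamma[m]$ denotes the stabilizer of an odd characteristic $m$, then $\cA_6^-=\Gamma[m]\backslash\HH_6$ and $\cA_6^{--}=(\Gamma[m_1]\cap\Gamma[m_2])\backslash\HH_6$.

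\subsection{The boundary divisors}
Let $\Gamma_6(2)\subset\Gamma\subset\Gamma_6$. We write $M_w(\Gamma)$ for the space of holomorphic functions $G$ on $\HH_6$ such that $G|\gamma:=(\det J)^{-w}G(\gamma\tau)$ equals $G$ for all $\gamma\in\Gamma$. Such a form has a Fourier expansion $G=\sum_T a(T)e(\tr T\tau)$, indexed by rational positive semidefinite matrices $T$. A primitive vector $v\in\ZZ^6$ determines a boundary divisor, and we put
$$\ord_v(G):=\min\{v^tTv: a(T)\neq0\}.$$
Thus the form $F\in M_{14}(\Gamma_6)$ of \cite{DSS} satisfies $\ord_v(F)\geq2$ for all $v$.

For an integral symmetric matrix $B$, let $\mathsf t_B\in\Gamma_6$ be the translation $\tau\mapsto\tau+B$. The ramification index over $\cA_6$ of the divisor attached to $v$ is
$$r_\Gamma(v):=\min\{r\geq1:\mathsf t_{rvv^t}\in\Gamma\}\in\{1,2\},$$
and $G$ vanishes along it to order $r_\Gamma(v)\ord_v(G)$. The translation by $vv^t$ multiplies the $n$-th term of $\theta_m$ by $e\bigl(\frac12(n^tv)^2\bigr)$. If $v^tm'$ is odd, this factor is the constant $e(1/8)$. If $v^tm'$ is even, it equals $e(n^tv/2)$, so that $m''$ is replaced by $m''+v$. Hence
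\begin{equation}\label{ram}
r_{\Gamma[m]}(v)=\begin{cases}1,&\text{if } v^tm'\text{ is odd},\\ 2,&\text{if } v^tm'\text{ is even}.\end{cases}
\end{equation}
The two cases define $\alpha_0$ and $\beta_0$ respectively.

\subsection{Extending pluricanonical forms}
If a linear map of finite order has eigenvalues $e(a_i)$ with $0\leq a_i<1$, its \emph{age} is $\sum a_i$. We use the following result of Tai \cite[\S4]{T}: \emph{if $g\geq5$ and $\gamma\in\Gamma_g\setminus\{\pm1\}$ fixes $\tau\in\HH_g$, then $\gamma$ acts on $T_\tau\HH_g$ with age at least $1$.} We write $d\tau=\bigwedge_{i\leq j}d\tau_{ij}$.

\begin{theorem}\label{ext}
Let $\Gamma_6(2)\subset\Gamma\subset\Gamma_6$, $k\geq1$ and $G\in M_{7k}(\Gamma)$. Assume that
\begin{equation}\label{hyp}
\ord_v(G|\gamma)\geq\frac{k}{r_{\gamma^{-1}\Gamma\gamma}(v)}
\end{equation}
for all $\gamma\in\Gamma_6$ and all primitive $v\in\ZZ^6$. Then $\omega:=G\,(d\tau)^{\otimes k}$ is regular on every smooth projective model of $\Gamma\backslash\HH_6$.
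\end{theorem}

\begin{proof}
\emph{Step 1: a bound on Fourier indices.} We claim that every $T$ occurring in $G$ satisfies
\begin{equation}\label{trace}
\tr(TB)\geq k\quad\text{for all positive semidefinite } B\neq0\text{ with }\mathsf t_B\in\Gamma .
\end{equation}
Let $p$ be the rank of $B$. If $p=1$, then $B=jvv^t$ with $v$ primitive and $j\geq r_\Gamma(v)$, and we apply (\ref{hyp}). If $p\geq2$, choose a basis of $\ZZ^6$ in which $B=B_0\oplus0$ with $B_0$ of size $p$, and let $T_0$ be the corresponding block of $T$. By (\ref{hyp}), $T_0$ takes values at least $k/2$ on non-zero integral vectors. The inequality of arithmetic and geometric means, followed by Hermite's inequality, gives
$$\tr(TB)\geq p\,(\det T_0\det B_0)^{1/p}\geq p\Bigl(\frac34\Bigr)^{(p-1)/2}(\det B_0)^{1/p}\cdot\frac k2 .$$
This exceeds $k$ when $3\leq p\leq6$, and also when $p=2$ and $\det B_0\geq2$. If $p=2$ and $\det B_0=1$, then $B=v_1v_1^t+v_2v_2^t$ with $v_1,v_2$ primitive, so $\tr(TB)\geq k/2+k/2$. This proves (\ref{trace}). The same argument applies to every conjugate pair $(\gamma^{-1}\Gamma\gamma,G|\gamma)$.

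\emph{Step 2: toroidal charts.} Let $X$ be a smooth projective toroidal compactification of $\Gamma_6(4)\backslash\HH_6$, defined by a $\mathrm{GL}_6(\ZZ)$-admissible decomposition into regular cones, see \cite{AMRT} and \cite[Chapter IV]{FC}. After a barycentric subdivision, an element of $\mathrm{GL}_6(\ZZ)$ preserving a cone fixes it pointwise. The finite group $H=\Gamma/\pm\Gamma_6(4)$ acts faithfully on $X$.

Let $x\in X$. After conjugating $(\Gamma,G)$, we may assume that $x$ lies over the standard cusp of some corank $p$, with $0\leq p\leq6$. Write $\tau=\left(\begin{smallmatrix}\tau_1&\tau_2\\ \tau_2^t&\tau_3\end{smallmatrix}\right)$ with $\tau_3$ of size $p$. Near $x$, the variety $X$ is isomorphic to an open subset of the product of $\HH_{6-p}\times\CC^{(6-p)p}$ with a torus embedding of $\Sym_p(\CC)/4\Sym_p(\ZZ)$. The point $x$ lies on the stratum of a cone $\sigma$ containing a positive definite matrix. Extend the generators $\rho_1,\ldots,\rho_d$ of $\sigma$ to a basis $(\rho_i)$ of $4\Sym_p(\ZZ)$, and let $(q_i)$ be the dual coordinates on the torus. The boundary is $\{q_1\cdots q_d=0\}$, the form $d\tau$ generates the log canonical bundle, and
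\begin{equation}\label{monomial}
e(\tr T\tau)=(\text{unit})\cdot\prod_{i\leq d}q_i^{\,\tr(T\rho_i)} .
\end{equation}
Taking $B=\rho_i$ in (\ref{trace}), we see that $\omega$ is regular on $X$.

\emph{Step 3: reduction to fixed points.} Let $E$ be a prime divisor on a smooth model of $\Gamma\backslash\HH_6$. Choose a prime divisor $E'$ above it on a smooth $H$-equivariant modification of $X$, and let $\nu$ be the order of vanishing along $E'$. Let $r$ be the ramification index of $E'$ over $E$. By Riemann-Hurwitz, $k+\nu(\omega)=r\,(k+\ord_E\omega)$, so we must prove that
\begin{equation}\label{goal}
k+\nu(\omega)\geq rk .
\end{equation}
For $r=1$ this follows from Step 2, so assume $r>1$. The subgroup of $H$ fixing $E'$ pointwise is cyclic of order $r$. Let $h$ be the generator acting on the conormal line by $e(1/r)$. Every local eigenfunction $\phi$ of $h$ then has eigenvalue $e(\nu(\phi)/r)$.

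Let $x\in X$ be the image of a general point of $E'$. It is fixed by $h$. Choose coordinates $x_i$ centred at $x$ which are eigenfunctions, with eigenvalues $e(a_i)$, where $0\leq a_i<1$. Then $\nu(x_i)\geq ra_i$. Since $\omega$ is regular at $x$ and $\bigwedge dx_i/x_i$ has at most a simple pole along $E'$, we get
$$k+\nu(\omega)\geq k\sum\nu(x_i)\geq rk\sum a_i .$$
Hence (\ref{goal}) holds if $h$ has age at least $1$ at $x$.

\emph{Step 4: the stabilizers.} We work in the chart of Step 2, and represent $h$ by an element of $\Gamma$ which stabilizes the cusp and fixes $x$ in the chart. Let $(\gamma_1,U)\in\Gamma_{6-p}\times\mathrm{GL}_p(\ZZ)\subset\Gamma_6$ be its Levi component.

Suppose first that $(\gamma_1,U)\neq\pm1$. The element $\gamma_1$ fixes the coordinate $\tau_1$ of $x$, and $U$ fixes $\sigma$ pointwise. Choose a positive definite $R\in\sigma$. Then $(\gamma_1,U)$ fixes $\mathrm{diag}(\tau_1,iR)\in\HH_6$, and by Tai's result it has age at least $1$ there. Now $h$ acts block triangularly on the tangent space to the stratum of $\sigma$ at $x$. The diagonal blocks are the actions of $(\gamma_1,U)$ on the $\tau_1$-directions, on the $\tau_2$-directions and on $\Sym_p(\CC)/\CC\sigma$. Since $U$ acts trivially on $\CC\sigma$, every eigenvalue of $(\gamma_1,U)$ other than $1$ is an eigenvalue of $h$ at $x$, with at least the same multiplicity. So $h$ has age at least $1$.

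Otherwise we may change the sign so that $(\gamma_1,U)=1$. Then $h$ sends $\tau_2$ to $\tau_2+\tau_1M+N$ for some integral matrices $M,N$, and these vanish because $x$ is fixed. Thus $h=\mathsf t_S$ with $S=\sum s_i\rho_i\in\Sym_p(\ZZ)$. The eigenvalue of $q_i$ is $e(s_i)$, so $\nu(q_i)/r\equiv s_i$ modulo $\ZZ$. Moreover $\nu(q_i)=0$ for $i>d$. Therefore
$$B:=\frac1r\sum_{i\leq d}\nu(q_i)\rho_i\equiv S\mod 4\Sym_p(\ZZ).$$
The matrix $B$ is positive semidefinite, $\mathsf t_B\in\Gamma$, and $B\neq0$ because $h\neq1$. By (\ref{monomial}) and (\ref{trace}), $\nu(G)\geq r\min_T\tr(TB)\geq rk$. As $d\tau$ has at most a simple pole along $E'$, we obtain (\ref{goal}).
\end{proof}

\section{The cubic threefold of an odd theta divisor}

We construct the forms of \cite{MSV} by the classical Clebsch transfer principle, since we need to count the theta factors in each monomial. Let $I\in\cI_k$, so that $I(f\circ A)=(\det A)^{3k}I(f)$ for $A\in\mathrm{GL}_5$. Given a linear form $\ell\neq0$ and a cubic form $c$ on $\CC^6$, choose a basis $e_0,\ldots,e_5$ of determinant $1$ such that $e_1,\ldots,e_5$ span $\ker\ell$, and set
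$$\widetilde I(\ell,c):=\ell(e_0)^{3k}\,I\bigl(c(y_1e_1+\cdots+y_5e_5)\bigr).$$
This is independent of the basis. It is a regular function outside the locus $\{\ell=0\}$, which has codimension $6$, hence it is a polynomial. It has degree $3k$ in $\ell$ and degree $5k$ in $c$. For $A\in\mathrm{GL}_6$ and any quadratic form $Q$ we have
\begin{equation}\label{clebsch}
\widetilde I(\ell\circ A,c\circ A)=(\det A)^{3k}\,\widetilde I(\ell,c)\quad\text{and}\quad\widetilde I(\ell,c+Q\ell)=\widetilde I(\ell,c).
\end{equation}
For an odd characteristic $m$ we define $\Phi_I[m](\tau):=\widetilde I(\ell_m,c_m)$.

\vskip 4pt
\noindent\emph{Proof of Theorem \ref{class}.} The construction clearly respects sums and products. By (\ref{clebsch}), the exponential factor in (\ref{transf}) does not affect $\Phi_I[m]$, and the change of the variable $z$ contributes $(\det J)^{3k}$. Each monomial of $\widetilde I$ has $8k$ factors, so the scalar in (\ref{transf}) contributes $\zeta^{8k}(\det J)^{4k}=(\det J)^{4k}$. Hence
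\begin{equation}\label{phi}
\Phi_I[\gamma m](\gamma\tau)=(\det J)^{7k}\,\Phi_I[m](\tau)\quad\text{for all }\gamma\in\Gamma_6 .
\end{equation}
In particular $\Phi_I[m]\in M_{7k}(\Gamma[m])$.

Fix a primitive $v\in\ZZ^6$. The $n$-th term of $\theta_m$ has Fourier index $T=\frac12nn^t$, for which $v^tTv=\frac12(n^tv)^2$. If $v^tm'$ is odd, this is at least $1/8$ for every $n$. There are $8k$ factors, so $\ord_v\Phi_I[m]\geq k$.

If $v^tm'$ is even, then $n^tv$ is an integer. Compute $\widetilde I$ in a basis of determinant $1$ whose first vector is $v$. Up to constants, the coefficients of $\ell_m$ and $c_m$ are derivatives of $\theta_m$ at $z=0$, each involving $\partial_v$ at most three times. By (\ref{clebsch}), applied to diagonal matrices, each monomial of $\widetilde I$ involves $\partial_v$ exactly $3k$ times. So at least $k$ of its factors involve $\partial_v$. In such a factor only terms with $n^tv\neq0$ survive, and these have $v^tTv\geq1/2$. Therefore $\ord_v\Phi_I[m]\geq k/2$.

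In view of (\ref{ram}) and (\ref{phi}), the form $\Phi_I[m]$ satisfies (\ref{hyp}). That is, it vanishes to order at least $k$ along both $\alpha_0$ and $\beta_0$. \hfill$\Box$

\begin{remark}
In genus $g$ the same count leads to the class $\frac{g+8}{2}\lambda-\frac{g+2}{8}\alpha_0-\beta_0$. These coefficients are half of the corresponding ones for the divisor of odd spin curves with non-reduced support, computed in \cite{FV}. The class equals the canonical class $(g+1)\lambda-\alpha_0-\beta_0$ only for $g=6$.
\end{remark}

Next we evaluate $\Phi_I[m]$ on suitable arcs in $\HH_6$. The theta divisor of the intermediate Jacobian of a smooth cubic threefold has a unique singular point. It is a triple point, and its projectivized tangent cone is the cubic itself, see \cite{B}. By uniqueness, on a symmetric theta divisor this point is $2$-torsion. Consequently every smooth cubic form in five variables is $\mathrm{GL}_5$-equivalent to a form $f$ such that
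\begin{equation}\label{ij}
\vartheta(z):=\theta_\xi(\tau_f,z)=f(z)+\vartheta_5(z)+\vartheta_7(z)+\cdots
\end{equation}
for some $\tau_f\in\HH_5$ and some odd characteristic $\xi$. Here $\vartheta_n$ is homogeneous of degree $n$, and $\vartheta_3=f$.

Fix such an $f$ and a vector $w\in\CC^5$ with $f(w)=1$, and introduce the linear form
\begin{equation}\label{polar}
x_w(z):=\frac16\,\partial_w^2f(z)=\frac13\sum_{i=1}^5\frac{\partial f}{\partial z_i}(w)\,z_i .
\end{equation}
For $\tau_0\in\HH_1$, $a\in\CC$ and small $s\in\CC$, we consider the arc
$$\tau(s):=\begin{pmatrix}\tau_0&s\,w^t\\ s\,w&\tau_f+2\pi i\,as^2\,ww^t\end{pmatrix}\in\HH_6 .$$
Let $m_+$ and $m_-$ be the odd characteristics obtained by joining to $\xi$ the even genus one characteristics $(0,0)$ and $(0,1)$ respectively. Put $q=e^{\pi i\tau_0}$ and $t=2\pi iz_0$, where $z_0$ is the first coordinate of $\CC^6$. The two genus one theta functions are then $\Theta_q(t)$ and $\Theta_{-q}(t)$, where $\Theta_q(t)=\sum_{n\in\ZZ}q^{n^2}e^{nt}$. Define $\mu_j=\mu_j(q)$ by
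$$\log\frac{\Theta_q(t)}{\Theta_q(0)}=\mu_2\frac{t^2}{2}+\mu_4\frac{t^4}{24}+\mu_6\frac{t^6}{720}+\cdots .$$
From $\log\Theta_q(t)=2q\cosh t-q^2(1+\cosh2t)+O(q^3)$ we find
\begin{equation}\label{mu}
\mu_2=2q+O(q^2),\qquad\mu_4=2q-16q^2+O(q^3),\qquad\mu_6=2q+O(q^2).
\end{equation}
From now on $q\neq0$ is small, so that $\mu_4(\pm q)\neq0$. We set $\psi(q):=(2\pi i)^3\,\Theta_q(0)^8\mu_4(q)^3$.

\begin{lemma}\label{arc}
Put $b=a+\mu_2$ and
$$\varepsilon=\frac{27b^2}{2\mu_4}-\frac{9\mu_6b^3}{2\mu_4^3}-\frac{27b^4}{2\mu_4^2}.$$
Then for every $I\in\cI_k$,
$$\Phi_I[m_+](\tau(s))=\bigl(\psi(q)s^9\bigr)^k\Bigl(I(f+\varepsilon x_w^3)+O(s^2)\Bigr).$$
The same formula holds for $m_-$, with $q$ replaced by $-q$ throughout.
\end{lemma}

\begin{proof}
Put $\partial=s\,\partial_w$. Comparing the theta series term by term gives the following identity of power series in $s$, $t$ and $z$:
$$\theta_{m_+}(\tau(s),z_0,z)=\exp\bigl(\tfrac a2\partial^2\bigr)\,\Theta_q(t+\partial)\,\vartheta(z)=\Theta_q(0)\,e^{\mu_2t^2/2}\,e^{\mu_2t\partial}\,\Psi,$$
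where
$$\Psi=\exp\bigl(\tfrac b2\partial^2\bigr)\Bigl(1+\frac{\mu_4}{24}(t+\partial)^4+\frac{\mu_6}{720}(t+\partial)^6+\cdots\Bigr)\vartheta(z)=:\sum_{i,j}p_{ij}\,t^i\partial^j\vartheta(z).$$
The operator $e^{\mu_2t\partial}$ is the substitution $z\mapsto z+\mu_2st\,w$, which has determinant $1$. By (\ref{clebsch}), neither it nor the factor $e^{\mu_2t^2/2}$ changes $\widetilde I$. The coefficients we need are
$$p_{00}=1,\quad p_{11}=0,\quad p_{02}=\frac b2,\quad p_{13}=\frac{\mu_4}{6},\quad p_{22}=\frac{\mu_4}{4},\quad p_{33}=\frac{\mu_6}{36}+\frac{b\mu_4}{12}.$$

We use the coordinate $u=st$ in place of $t$. The term $t^i\partial^j\vartheta_n$ is homogeneous of degree $i+n-j$ in $(u,z)$, and carries the factor $s^{j-i}$. This factor is $s^{n-1}$ for a linear term and $s^{n-3}$ for a cubic term. So the leading contributions come from $n=3$. Since $\partial_w^2f=6x_w$ and $\partial_w^3f=6$, the linear and cubic parts of $\Psi$ are
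\begin{equation}\label{lc}
\begin{aligned}
\ell&=s^2\bigl(3b\,x_w+\mu_4u+O(s^2)\bigr),\\
c&=f+\frac{3\mu_4}{2}\,u^2x_w+\Bigl(\frac{\mu_6}{6}+\frac{b\mu_4}{2}\Bigr)u^3+O(s^2).
\end{aligned}
\end{equation}
On the hyperplane $\ell=0$ we have $u=-3b\,x_w/\mu_4+O(s^2)$, hence $c=f+\varepsilon x_w^3+O(s^2)$. In the coordinates $(u,z)$ this gives
$$\widetilde I(\ell,c)=(s^2\mu_4)^{3k}\bigl(I(f+\varepsilon x_w^3)+O(s^2)\bigr).$$
Returning from $u=2\pi is\,z_0$ to $z_0$ multiplies this by $(2\pi is)^{3k}$, and the constant $\Theta_q(0)$ contributes $\Theta_q(0)^{8k}$.
\end{proof}

We now choose $a=-\mu_2(-q)$. For $m_-$ this gives $b=\varepsilon=0$. For $m_+$ it gives $b=4q+O(q^2)$, and we write $\varepsilon(q)$ for the resulting value of $\varepsilon$. By (\ref{mu}), $\psi(q)$ is a non-zero constant times $q^3(1-8q+O(q^2))$, and
\begin{equation}\label{first}
\varepsilon(q)=(108-72)q+O(q^2)=36q+O(q^2),\qquad \chi(q):=\frac{\psi(-q)^2}{\psi(q)^2}=1+32q+O(q^2).
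\end{equation}
Both functions are holomorphic at $q=0$.

\vskip 4pt
\noindent\emph{Proof of Theorem \ref{indep}.} Let $\mathfrak p\subset\cI[Y]$ be the kernel. It is a homogeneous prime ideal. By (\ref{phi}), and because $F$ is modular for $\Gamma_6$, it does not depend on the odd characteristic $m$.

If $I\in\cI_k$ is non-zero, we can choose $f$ as in (\ref{ij}) with $I(f)\neq0$. Lemma \ref{arc} for $m_-$ then shows that $\Phi_I[m_-]\neq0$. Hence $\mathfrak p\cap\cI=0$. This says that the rational map from $\cA_6^-$ to the moduli space $\mathrm{Proj}\,\cI$ of cubic threefolds is dominant.

Suppose that $\mathfrak p\neq0$. Choose a non-zero homogeneous element
$$P=\sum_{j=0}^nI_jY^j\in\mathfrak p,\qquad I_j\in\cI_{k-2j},$$
of least degree $n\geq1$ in $Y$. It is irreducible over the fraction field of $\cI$, and $I_0\neq0$ because $F\neq0$. Therefore a general smooth cubic form $f$ has the following two properties.
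\begin{enumerate}
\item[(i)] The polynomial $P(f,Y)\in\CC[Y]$ has $n$ distinct non-zero roots.
\item[(ii)] The sextic $f^2$ and the $35$ cubic monomials in the partial derivatives of $f$ are linearly independent.
\end{enumerate}
Indeed, (ii) is an open condition, and it holds for the Fermat cubic. Both properties are $\mathrm{GL}_5$-invariant, so we may assume that $f$ is also as in (\ref{ij}).

Fix $w$ and $q$, and put $y(s):=F(\tau(s))/\bigl(\psi(-q)s^9\bigr)^2$, a meromorphic function of $s$. Apply Lemma \ref{arc} to the relation $\sum_j\Phi_{I_j}[m_-]F^j=0$. It shows that $y(s)$ is a root of a polynomial of degree $n$ which tends to $P(f,Y)$ as $s\to0$. Since $I_n(f)\neq0$, the function $y(s)$ is bounded, and it tends to a root $\rho$ of $P(f,Y)$. Applying the lemma to the same relation for $m_+$, we obtain
\begin{equation}\label{rel}
P\bigl(f+\varepsilon(q)x_w^3,\ \chi(q)\rho\bigr)=0 .
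\end{equation}
There are only finitely many roots. For fixed $w$, one of them therefore satisfies (\ref{rel}) along a sequence of values of $q$ tending to $0$, and hence for all small $q$. Let $L_\rho$ be the differential at $f$ of the function $P(\,\cdot\,,\rho)$; it is a linear functional on cubic forms. Differentiating (\ref{rel}) at $q=0$ and using (\ref{first}) gives
\begin{equation}\label{der}
36\,L_\rho(x_w^3)=-32\,\rho\,\frac{\partial P}{\partial Y}(f,\rho).
\end{equation}

The affine hypersurface $\{f(w)=1\}$ is irreducible, so a single root $\rho$ satisfies (\ref{der}) at all its points $w$. By (i), the right hand side of (\ref{der}) is a non-zero constant. The left hand side is homogeneous of degree $6$ in $w$. It follows that $L_\rho(x_w^3)$ is a non-zero constant multiple of $f(w)^2$ on all of $\CC^5$. By (\ref{polar}), $L_\rho(x_w^3)$ is a cubic form in the partial derivatives of $f$ at $w$. This contradicts (ii), so $\mathfrak p=0$. \hfill$\Box$

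\vskip 4pt
A second odd characteristic cuts out a hyperplane section of the cubic threefold. The discriminant of this surface has smaller slope along the unramified boundary than the canonical class requires.

\begin{theorem}\label{pair}
For distinct odd characteristics $m_1,m_2$ there exists a non-zero form
$$G[m_1,m_2]\in M_{64}\bigl(\Gamma[m_1]\cap\Gamma[m_2]\bigr)$$
such that $\ord_vG[m_1,m_2]\geq10$ whenever $v^tm_1'$ and $v^tm_2'$ are both odd. Moreover $G[\gamma m_1,\gamma m_2]\,|\gamma=G[m_1,m_2]$ for all $\gamma\in\Gamma_6$.
\end{theorem}

\begin{proof}
Let $\Delta$ be the discriminant of cubic forms in four variables. It has degree $32$, so it transforms by $\det^{24}$. For independent linear forms $\ell_1,\ell_2$ on $\CC^6$, choose a basis $e_0,\ldots,e_5$ of determinant $1$ such that $e_2,\ldots,e_5$ span their common kernel, and put
$$\widetilde\Delta(\ell_1,\ell_2,c):=\bigl((\ell_1\wedge\ell_2)(e_0,e_1)\bigr)^{24}\,\Delta\bigl(c(y_2e_2+\cdots+y_5e_5)\bigr).$$
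As before, this extends to a polynomial. It has degrees $24$, $24$ and $32$ in its three arguments, transforms by $\det^{24}$ under $\mathrm{GL}_6$, and depends on $c$ only modulo $\ell_1$ and $\ell_2$.

Set $G[m_1,m_2]:=\widetilde\Delta(\ell_{m_1},\ell_{m_2},c_{m_1})$. Each monomial has $56$ factors from $\theta_{m_1}$ and $24$ from $\theta_{m_2}$. Both numbers are divisible by $8$, so (\ref{transf}) gives the transformation law, with weight $80/2+24=64$. If $v^tm_1'$ and $v^tm_2'$ are odd, each of the $80$ factors has order at least $1/8$, which gives the bound on $\ord_v$.

By double transitivity, it remains to check that $G[m_-,m_+]\neq0$. Consider the arc $\tau(s)$ with $a=-\mu_2(-q)$, in the coordinates $(u,z)$. The substitutions $z\mapsto z+\mu_2(\pm q)\,u\,w$ from the proof of Lemma \ref{arc} do not depend on $s$ and are the identity on $\{u=0\}$. We have $b=0$ for $m_-$ and $b\neq0$ for $m_+$. So by (\ref{lc}), the common kernel of $\ell_{m_-}$ and $\ell_{m_+}$ tends to $\{u=x_w=0\}$ as $s\to0$. The restriction of $c_{m_-}$ to this kernel tends to a non-zero multiple of $f|_{\{x_w=0\}}$. The polar map $w\mapsto x_w$ of a smooth cubic is dominant, so for general $w$ the limit is a smooth cubic surface. Thus $G[m_-,m_+](\tau(s))\neq0$ for small $s\neq0$.
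\end{proof}

\noindent\emph{Proof of Theorem \ref{main}.} For the group $\Gamma[m]$, condition (\ref{hyp}) holds for the forms $\Phi_I[m]$ by Theorem \ref{class}, and it holds for $F$ with $k=2$. By Theorem \ref{ext} these forms belong to the canonical ring of a smooth projective model of $\cA_6^-$. By Theorem \ref{indep} they generate a copy of $\cI[Y]$. The ring $\cI$ has dimension $35-24=11$, so $\cI[Y]$ has dimension $12$, and $\kappa(\cA_6^-)\geq11$.

Now let $\Gamma=\Gamma[m_1]\cap\Gamma[m_2]$ and $G=G[m_1,m_2]$. For $n\geq1$ and $G'\in M_{6n}(\Gamma_6)$, the form $(GF^5)^nG'$ has weight $134n+6n=7\cdot20n$. By (\ref{ram}) and Theorem \ref{pair}, its order at $v$ is at least $20n$ if $r_\Gamma(v)=1$, and at least $10n$ if $r_\Gamma(v)=2$. The same holds for all its conjugates. So Theorem \ref{ext} applies with $k=20n$, and the $20n$-th plurigenus of $\cA_6^{--}$ is at least $\dim M_{6n}(\Gamma_6)$. For sufficiently divisible $n$ this dimension grows like $n^{21}$. Hence $\cA_6^{--}$ is of general type. \hfill$\Box$

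\begin{thebibliography}{AMRT}

\bibitem[AMRT]{AMRT} A. Ash, D. Mumford, M. Rapoport and Y.-S. Tai, \emph{Smooth compactifications of locally symmetric varieties}, second edition, Cambridge University Press, 2010.

\bibitem[B]{B} A. Beauville, \emph{Les singularit\'es du diviseur $\Theta$ de la jacobienne interm\'ediaire de l'hypersurface cubique dans $\mathbf P^4$}, in: Algebraic threefolds (Varenna, 1981), Lecture Notes in Math. 947, Springer, 1982, 190--208.

\bibitem[DSS]{DSS} M. Dittmann, R. Salvati Manni and N. Scheithauer, \emph{Harmonic theta series and the Kodaira dimension of $\mathcal A_6$}, Algebra Number Theory \textbf{15} (2021), 271--285.

\bibitem[FC]{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[F]{F} G. Farkas, \emph{The birational type of the moduli space of even spin curves}, Adv. Math. \textbf{223} (2010), 433--443.

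\bibitem[FV]{FV} G. Farkas and A. Verra, \emph{The geometry of the moduli space of odd spin curves}, Ann. of Math. \textbf{180} (2014), 927--970.

\bibitem[Fr]{Fr} E. Freitag, \emph{Siegelsche Modulfunktionen}, Springer, 1983.

\bibitem[I]{I} J.-I. Igusa, \emph{Theta functions}, Springer, 1972.

\bibitem[MSV]{MSV} C. McCrory, T. Shifrin and R. Varley, \emph{Siegel modular forms generated by invariants of cubic hypersurfaces}, arXiv:alg-geom/9403005.

\bibitem[M]{M} D. Mumford, \emph{On the Kodaira dimension of the Siegel modular variety}, in: Algebraic geometry -- open problems (Ravello, 1982), Lecture Notes in Math. 997, Springer, 1983, 348--375.

\bibitem[T]{T} Y.-S. Tai, \emph{On the Kodaira dimension of the moduli space of abelian varieties}, Invent. Math. \textbf{68} (1982), 425--439.

\bibitem[W]{W} H. Wang, \emph{The Kodaira dimension and minimal models of $\mathcal A_6$}, arXiv:2610.40136.

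\end{thebibliography}
\end{document}
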